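\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{szconj}[theorem]{Simple Zero Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Common zeros of $3$-adic $L$-functions]
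{The common zeros of the two $3$-adic $L$-functions of a cusp form of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In the 1970s Amice, V\'elu and Vishik attached two $p$-adic $L$-functions to an
eigenform that is not ordinary at $p$. If the form has level one and weight
$2$ mod $4$, then both vanish at the central point. Conjectures of Mazur, Tate and
Teitelbaum (1986) and Perrin-Riou (1995) lead one to expect that the pair vanishes
there to order exactly one. In this paper we prove this for $p=3$ and every such
eigenform. More generally we show, for level one and every weight, that the two
$3$-adic $L$-functions have no common zero outside the interpolation range and no
common multiple zero inside it. The proof uses modular symbols and representations
of $\PGL_2(\Q_3)$ mod $3$.
\end{abstract}

\maketitle

\section{Some conjectures on $p$-adic $L$-functions}
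\label{sec:intro}

In 1973, Manin \cite{Ma} showed how the periods of a cusp form of level one can be
interpolated $p$-adically. His construction was extended to non-ordinary primes by
Amice and V\'elu \cite{AV} and by Vishik \cite{Vi}. Let
$$
f=\sum_{n=1}^\infty a_nq^n
$$
be a normalized cuspidal Hecke eigenform of weight $k=2r$ on $\SL_2(\Z)$. Let $p$ be
an odd prime, fix an embedding of $\overline{\Q}$ in $\C_p$, and write
$$
X^2-a_pX+p^{k-1}=(X-\alpha)(X-\beta).
$$
When $\abs{a_p}_p<1$ each root gives a distribution on $\Z_p^\times$, and so there are
two analytic functions
\begin{equation}
L_\alpha(\chi)=\int_{\Z_p^\times}\chi(x)\,x^{r-1}\,d\mu_\alpha,\qquad
L_\beta(\chi)=\int_{\Z_p^\times}\chi(x)\,x^{r-1}\,d\mu_\beta
\label{eq:Ldef}
\end{equation}
of a continuous character $\chi:\Z_p^\times\to\C_p^\times$. We call $\chi$
\textit{critical} if $\chi(x)=x^j\psi(x)$, where $j$ is an integer, $\abs{j}\le r-1$,
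and $\psi$ has finite order. At such a character both functions interpolate the
complex value $L(f,\overline{\psi},r+j)$. Thus the trivial character $\chi=1$ is the
central point.

In 1986, Mazur, Tate and Teitelbaum \cite{MTT} conjectured that, in the absence of an
exceptional zero, the $p$-adic and complex $L$-functions vanish to the same order at
the center. In Perrin-Riou's theory \cite{PR95} the two functions \eqref{eq:Ldef} are
the coordinates of a single vector-valued $p$-adic $L$-function, whose order of
vanishing is the smaller of the two orders. If $k\equiv2\pmod4$, the functional
equation forces $L(f,r)=0$, and in level one no further vanishing is expected
(compare \cite{CF}). Putting these expectations together we have the following.

\begin{szconj}
\label{conj:SZ}
Suppose that $k\equiv2\pmod4$ and $\abs{a_p}_p<1$. Then
\begin{equation}
\min\left(\ord_{\chi=1}L_\alpha,\ \ord_{\chi=1}L_\beta\right)=1.
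\label{eq:SZ}
\end{equation}
\end{szconj}

In weight two there are several results of this kind. They come from $p$-adic
Gross--Zagier formulas together with the non-vanishing of a $p$-adic height. See
Perrin-Riou \cite{PR87} and Bertrand \cite{Bert} for elliptic curves with complex
multiplication, Kobayashi \cite{Ko} for supersingular primes, and B\"uy\"ukboduk,
Pollack and Sasaki \cite{BPS} for at least one of the two roots at a good ordinary
prime. All of these start from the hypothesis that the complex $L$-function has a
simple zero.

One may also ask where else $L_\alpha$ and $L_\beta$ vanish together. For supersingular
elliptic curves this problem was raised by Kurihara and Pollack \cite{KP}. Earlier,
Kurihara \cite{Ku} had determined the Iwasawa theory of such a curve under hypotheses
that include the algebraic central value being a $p$-adic unit. In higher weight
Pollack and Weston \cite{PW} computed Iwasawa invariants of Mazur--Tate elements under
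restrictions on the weight or the slope. We do not know of an earlier proof of
\eqref{eq:SZ} in all weights, for any prime.

In this paper we treat both questions for $p=3$. By congruences of Hatada \cite{Ha},
the number $a_3/12$ is an algebraic integer. Hence $\abs{a_3}_3<1$ for every $f$.
It also follows that $a_3^2\ne4\cdot3^{k-1}$, so that $\alpha\ne\beta$; see also
\cite{Go}.

\begin{theorem}
\label{thm:main}
Let $p=3$, and let $f$ be any normalized cuspidal eigenform of level one.
\begin{enumerate}
\item[(i)] If $\chi$ is not critical, then $L_\alpha(\chi)$ and $L_\beta(\chi)$ are not
both zero.
\item[(ii)] If $\chi$ is critical, then $L_\alpha$ and $L_\beta$ do not both vanish to
order two or more at $\chi$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:SZ}
Conjecture \ref{conj:SZ} is true for $p=3$, for every cuspidal eigenform of level one
and weight $k\equiv2\pmod4$.
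\end{theorem}

There is no hypothesis on the weight, the slope, the embedding or the complex
derivative $L'(f,r)$. We do not prove that \emph{each} of the two functions has a simple
zero, which is what the conjecture of Mazur, Tate and Teitelbaum would predict.

Following Breuil \cite{Br} and Emerton \cite{Em05}, we regard the modular symbol from
$0$ to $\infty$ as a linear form on a Banach space representation of $\PGL_2(\Q_3)$.
A common zero of the excluded kind allows us to divide this linear form by
$\gamma-c$, where $\gamma$ is a diagonal matrix and $c$ is a scalar. On reduction, the
quotient gives a non-zero linear form that is invariant under all diagonal matrices.
In the next section we show that no such form exists.

\section{Modular symbols mod $3$}
\label{sec:mod3}

The goal of this section is Theorem \ref{thm:noform}. Its proof is elementary, and it
does not involve the form $f$.

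We use the notation
$$
G=\PGL_2(\Q_3),\qquad K=\PGL_2(\Z_3),\qquad \Gamma=\PGL_2(\Z[1/3]),
$$
and
$$
t(u)=\mat u001,\qquad n(b)=\mat1b01,\qquad d=t(-1),\qquad \gamma=t(4).
$$
We have $G=\Gamma K$. The diagonal subgroup $T$ is topologically generated by $d$,
$\gamma$ and $t(3)$. We let $N=n(\Z_3)$, and we let $I$ be the subgroup of $K$ whose
elements are upper triangular and unipotent mod $3$. Both $N$ and $I$ are pro-$3$
groups. We define $\omega:\Q_3^\times\to\{\pm1\}$ by $\omega(3)=1$ and
$\omega(u)\equiv u\pmod 3$ for units $u$, and we also write $\omega$ for the character
$\omega\circ\det$ of $G$.

Let $\F$ be a finite field of characteristic $3$. All representations over $\F$ are
smooth, so a non-zero representation of a pro-$3$ group has a non-zero fixed vector.
We write $C(Y)$ for the locally constant functions $Y\to\F$, and $C_c(Y)$ for those of
compact support. The Steinberg representation
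$$
\St=C(\PP^1(\Q_3))/\F,\qquad (gh)(x)=h(g^{-1}x),
$$
is irreducible. Normalizing $h(\infty)=0$ identifies it with $C_c(\Q_3)$ as a
representation of the upper triangular matrices. We write $\one$ for the trivial
representation and $\delta_x$ for evaluation at $x$.

The space $\cS$ of \textit{modular symbols mod $3$} consists of the functions
$\Phi:G\to\F$ that are right invariant under an open subgroup and satisfy
\begin{equation}
\sum_i m_i\,\Phi(\sigma_i^{-1}g)=0\quad\text{whenever}\quad
\sum_i m_i\bigl((\sigma_i\infty)-(\sigma_i0)\bigr)=0.
\label{eq:rel}
\end{equation}
Here $g\in G$, $m_i\in\Z$, $\sigma_i\in\Gamma$, and the second sum is a divisor on
$\PP^1(\Q)$. The group $G$ acts on $\cS$ by right translation. By Manin's continued
fraction argument, every divisor of degree zero is a sum of $\SL_2(\Z)$-translates of
$(\infty)-(0)$. Since $G=\Gamma K$, we see that
\begin{equation}
\text{every value of $\Phi$ is a sum of values of $\Phi$ on $K$.}
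\label{eq:manin}
\end{equation}
This holds for a solution of \eqref{eq:rel} with values in any abelian group. We embed
$\St$ in $\cS$ by sending $h$ to the function
\begin{equation}
g\longmapsto h(g^{-1}\infty)-h(g^{-1}0).
\label{eq:Stemb}
\end{equation}

We need two lemmas.

\begin{lemma}
\label{lem:socle}
The space $\cS^I$ is spanned by $1_{\Z_3}\in\St$. Every non-zero subrepresentation of
$\cS$ contains $\St$.
\end{lemma}

\begin{proof}
Let $\Phi\in\cS^I$. The map $g\mapsto(g\infty\bmod3,\ \omega(g))$ identifies $K/I$ with
$\PP^1(\F_3)\times\{\pm1\}$. We apply \eqref{eq:rel} to the transformations $x\mapsto-x$,
$x\mapsto1/x$ and $x\mapsto1/(1-x)$, which have determinants $-1$, $-1$ and $1$. This gives
\begin{gather*}
\Phi(-x,-e)=\Phi(x,e),\qquad \Phi(1/x,-e)=-\Phi(x,e),\\
\Phi(0,e)+\Phi(1,e)+\Phi(\infty,e)=0.
\end{gather*}
Hence
$$
\Phi(0,\pm1)=\Phi(0,1),\qquad \Phi(\infty,\pm1)=-\Phi(0,1),\qquad
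\Phi(1,\pm1)=\Phi(-1,\pm1)=0.
$$
By \eqref{eq:manin} we have $\dim\cS^I\le1$. The vector $1_{\Z_3}$ is fixed by $I$ and
generates $\St$. Both statements follow.
\end{proof}

\begin{lemma}
\label{lem:haar}
\leavevmode
\begin{enumerate}
\item[(i)] A $\gamma$-invariant linear form on $C(\Z_3)$ is a multiple of $\delta_0$.
\item[(ii)] A $\gamma$-invariant linear form on $\St$ is a multiple of
$\delta_\infty-\delta_0$.
\item[(iii)] Neither $\omega$ nor $\St\otimes\omega$ has a non-zero $T$-invariant linear
form.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\ne0$ and $m\ge1$, the set $a(1+3^m\Z_3)$ is the disjoint union of three
translates of $a(1+3^{m+1}\Z_3)$ by powers of $\gamma$. Since $3=0$ in $\F$, a
$\gamma$-invariant form kills the characteristic function of this set. So it kills
every function with compact support in $\Q_3^\times$, and we obtain (i) and (ii). On
$\St\otimes\omega$ the element $d$ changes the sign of $\delta_\infty-\delta_0$, and $d$
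acts on $\omega$ by $-1$. This gives (iii).
\end{proof}

\begin{theorem}
\label{thm:noform}
Let $V\subset\cS$ be a subrepresentation of length four, with composition factors
\begin{equation}
\St,\qquad \one,\qquad \St\otimes\omega,\qquad \omega.
\label{eq:JH}
\end{equation}
Then $V$ has no non-zero $T$-invariant linear form.
\end{theorem}

\begin{remark}
Extensions between representations like those in \eqref{eq:JH} were studied by Colmez
\cite[Chapter VII]{Co2} and Emerton \cite{Em10}. The proof of \eqref{eq:claim1} below is
a direct version of an argument with Emerton's functor of ordinary parts.
\end{remark}

By Lemma \ref{lem:socle}, a composition series of $V$ begins with $\St$. Let
$V_1\subset V_2$ be the consecutive terms for which $V_2/V_1\cong\St\otimes\omega$. The
representation $V_1/\St$ is finite dimensional, so its kernel is an open normal subgroup
and contains the image of $\SL_2(\Q_3)$. Thus $G$ acts on it through
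$\Q_3^\times/\Q_3^{\times2}$, which has order $4$. Therefore $V_1/\St$ is a direct
summand of $\one\oplus\omega$. We let $\lambda:V_1\to\F$ be the projection to $\one$,
with $\lambda=0$ if $\one$ does not occur.

We call a vector \textit{even} or \textit{odd} if $d$ acts on it by $1$ or by $-1$. The
operator
$$
\partial=n(1)-n(-1)
$$
interchanges even and odd vectors. It is a unit multiple of $n(1)-1$ in $\F[[N]]$. Hence
its kernel is the space of $N$-fixed vectors, and it is surjective on $C(\Z_3)$ and on
$\St=C_c(\Q_3)$. The vector $1_{\Z_3}\in\St\otimes\omega$ is odd and fixed by $N$. We
choose an odd lift $v\in V_2$, so that $\partial v$ is an even vector of $V_1$.

Now let $\theta$ be a $T$-invariant linear form on $V$. We prove in turn that
\begin{align}
\lambda(\partial v)&\ne0, \label{eq:claim1}\\
\theta(\St)&=0, \label{eq:claim2}\\
\theta(V_1)&=0. \label{eq:claim3}
\end{align}

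\subsubsection*{Proof of \eqref{eq:claim1}}
Suppose that $\lambda(\partial v)=0$. Since $\omega$ has no non-zero even vector, we have
$\partial v\in\St$. After subtracting an odd vector of $\St$ from $v$, we may assume that
$\partial v=0$.

The operator
$$
U=\sum_{i=0}^2\mat3i01
$$
acts on $N$-fixed vectors and commutes with $d$ and $\gamma$. It fixes
$1_{\Z_3}\in\St\otimes\omega$. We check that it is locally nilpotent on the odd part of
$V_1^N$. First, $U$ is zero on $V_1/\St$ because $3=0$. Next, if $h\in C_c(\Q_3)^N$ is
supported in $3^{-m}\Z_3$, then $U^mh$ is fixed by $N$ and supported in $\Z_3$. So $U^mh$
is a multiple of the even vector $1_{\Z_3}\in\St$, and it is zero when $h$ is odd.

It follows that $U-1$ is bijective on the odd part of $V_1^N$. Hence there is exactly one
odd $N$-fixed lift $v$ with $Uv=v$. By uniqueness $\gamma v=v$.

Let $I_m$ be the subgroup of $I$ in which the lower left entry is divisible by $3^m$. By
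smoothness and the Iwahori decomposition, $v$ is fixed by some $I_m$. Suppose that $m\ge2$
and $c\in3^{m-1}\Z_3$. Then
$$
\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}3&i\\0&1\end{pmatrix}
=\begin{pmatrix}3&i\\0&1\end{pmatrix}
\begin{pmatrix}1-ci&-ci^2/3\\3c&1+ci\end{pmatrix},
$$
and the last matrix lies in $I_m$. So $v=Uv$ is fixed by $I_{m-1}$, and by induction it is
fixed by $I_1=I$. Thus $v$ is a non-zero odd vector of $\cS^I$. This contradicts Lemma
\ref{lem:socle}, and proves \eqref{eq:claim1}.

\subsubsection*{Proof of \eqref{eq:claim2}}
By \eqref{eq:claim1} we have $\lambda\ne0$. So there is a subrepresentation
$V_0\subset V_1$ with $V_0/\St\cong\one$.

Suppose that $\theta(\St)\ne0$. By Lemma \ref{lem:haar} we may assume that
$\theta=\delta_\infty-\delta_0$ on $\St$. Let $w=\mat0110$ and
$\theta'=\frac12(\theta-w\theta)$. Then $\theta'$ is $T$-invariant, $w\theta'=-\theta'$, and
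$\theta'=\theta$ on $\St$. For distinct $x,y\in\PP^1(\Q_3)$ we define a linear form on $V_0$ by
$$
\theta_{x,y}=g\theta',\qquad\text{where } g0=x \text{ and } g\infty=y.
$$
It does not depend on the choice of $g$. We have $\theta_{y,x}=-\theta_{x,y}$, and
$\theta_{x,y}=\delta_y-\delta_x$ on $\St$.

For distinct $x$, $y$, $z$ the form
$$
\theta_{x,y}+\theta_{y,z}+\theta_{z,x}
$$
vanishes on $\St$, and is therefore $G$-invariant. Since $G$ is transitive on ordered
triples of distinct points, it does not depend on $(x,y,z)$. But it changes sign when $x$
and $y$ are interchanged. So it is zero.

Hence for each $u\in V_0$ there is a function $h_u$ on $\PP^1(\Q_3)$, unique up to an
additive constant, such that
$$
\theta_{x,y}(u)=h_u(y)-h_u(x).
$$
The subgroup that fixes both $u$ and $x$ has an open orbit through each $y\ne x$, so $h_u$
is locally constant. The map $u\mapsto h_u$ is then a $G$-equivariant projection
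$V_0\to\St$. Its kernel is a copy of $\one$ in $\cS$, contrary to Lemma \ref{lem:socle}.
This proves \eqref{eq:claim2}.

\subsubsection*{Proof of \eqref{eq:claim3}}
By \eqref{eq:claim2} and Lemma \ref{lem:haar}(iii), the restriction of $\theta$ to $V_1$ is a
multiple of $\lambda$. Suppose that it is a non-zero multiple. Then $\theta$ is defined on
$V_2/\ker\lambda$, which is an extension of $\St\otimes\omega$ by $\one$. Let $M$ be the
inverse image of $C(\Z_3)\subset\St\otimes\omega$ in this extension. We have an exact sequence
\begin{equation}
0\longrightarrow\F\longrightarrow M\longrightarrow C(\Z_3)\longrightarrow0,
\label{eq:M}
\end{equation}
which is equivariant for $N$ and $\gamma$. By \eqref{eq:claim1} we have $M^N=\F$.

We define
$$
\iota:M\longrightarrow C(\Z_3),\qquad \iota(u)(x)=\theta\bigl(n(-x)u\bigr).
$$
This map commutes with $N$, and it commutes with $\gamma$ because $\theta$ is
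$\gamma$-invariant. It sends $M^N$ onto the constants, so it is injective. The dual of
$C(\Z_3)$ is the power series ring $\F[[N]]$, so every proper $N$-stable subspace of
$C(\Z_3)$ is finite dimensional. Thus $\iota$ is also surjective.

By \eqref{eq:M} we now have a $\gamma$-equivariant isomorphism $C(\Z_3)/\F\cong C(\Z_3)$.
Composing it with $\delta_0$ gives a non-zero $\gamma$-invariant form on $C(\Z_3)$ that
kills the constants. This contradicts Lemma \ref{lem:haar}(i), and proves \eqref{eq:claim3}.

\medskip

Finally, both $\St$ and $\one$ occur in $V_1$. So every composition factor of $V/V_1$ is
$\St\otimes\omega$ or $\omega$. By \eqref{eq:claim3} and Lemma \ref{lem:haar}(iii) we have
$\theta=0$, and Theorem \ref{thm:noform} is proved.

\section{Proof of the theorem on common zeros}
\label{sec:proof}

From now on $p=3$. We let $E$ be a finite extension of $\Q_3$ that contains $\alpha$, $\beta$
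and the $a_n$, and we enlarge it when necessary. It has ring of integers $\OO$, uniformizer
$\varpi$ and residue field $\F$. A character $\chi$ of $\Z_3^\times$ is determined by its sign
$\chi(-1)$ and the point $X=\chi(4)-1$ of the open unit disc. Orders of vanishing are taken
with respect to $X$. We fix a sign $\epsilon=\pm1$ and work with the characters of this sign.

\subsection{Eigenfunctions on the tree}
\label{subsec:tree}

Let $W$ be the space of polynomials over $E$ of degree at most $k-2$. We let
$g=\mat{a}{b}{c}{e}\in G$ act on $W$ by the rule
$$
(g^{-1}P)(x)=(\det g)^{1-r}(cx+e)^{k-2}P\left(\frac{ax+b}{cx+e}\right).
$$
The lattice $W^\circ$ of polynomials over $\OO$ is stable under $K$, and $x^{r-1}$ is fixed
by $T$.

The cosets in $G/K$ are the vertices of the Bruhat--Tits tree. We identify
$\mat{3^n}a01K$ with the ball $B=a+3^n\Z_3$, where $n\in\Z$ and $a\in\Q_3$. The neighbors of
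$B$ are its three maximal sub-balls and the ball $B^+=a+3^{n-1}\Z_3$. We call the set of
vertices $3^n\Z_3$ the \textit{axis}. Let $\cE$ be the space of functions
$\xi:G/K\to W^*$ such that
\begin{equation}
\sum_{B'\text{ adjacent to }B}\xi(B')=3^{1-r}a_3\,\xi(B)
\label{eq:eigen}
\end{equation}
for all $B$. The action of $G$ is $(g\xi)(g'K)=g\cdot\xi(g^{-1}g'K)$. We say that $\xi$ is
\textit{bounded} if the numbers $\xi(gK)(gP)$, for $g\in G$ and $P\in W^\circ$, are bounded.
Equivalently, the numbers
\begin{equation}
3^{n(r-1)}\,\xi(a+3^n\Z_3)\left(\left(\frac{x-a}{3^n}\right)^j\right),\qquad 0\le j\le k-2,
\label{eq:bounded}
\end{equation}
are bounded.

We recall the modular symbol of $f$ \cite{Ma}, \cite[Chapter I]{MTT}. For a divisor
$D=(y)-(x)$ on $\PP^1(\Q)$ let
$$
m(D)(P)=\int_x^yf(z)P(z)\,dz,\qquad
m^\epsilon(D)=\frac{m(D)+\epsilon\,d\cdot m(dD)}{2\Omega^\epsilon}.
$$
The period $\Omega^\epsilon$ is chosen so that $m^\epsilon(D)(x^j)$ is always an integer of
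the field generated by the $a_n$. The symbol $m^\epsilon$ is not zero, and we regard it as
taking values in $W^*$.

Let $\eta=\one$ if $\epsilon=1$, and $\eta=\omega$ if $\epsilon=-1$. On $\Gamma$ the
character $\omega$ is the sign of the determinant, so
$\sigma\cdot m^\epsilon(D)=\eta(\sigma)\,m^\epsilon(\sigma D)$ for $\sigma\in\PGL_2(\Z)$. We may
therefore define
$$
\phi_D(\sigma K)=\eta(\sigma)\,\sigma\cdot m^\epsilon(\sigma^{-1}D),\qquad\sigma\in\Gamma.
$$
The function $\phi_D$ is bounded, and it satisfies \eqref{eq:eigen} because $f$ is an
eigenform of the third Hecke operator. It is additive in $D$, and
\begin{equation}
\sigma\phi_D=\eta(\sigma)\,\phi_{\sigma D},\qquad\sigma\in\Gamma.
\label{eq:equiv}
\end{equation}
We put $\phi=\phi_{(\infty)-(0)}$. Every $\phi_D$ is a sum of translates of $\phi$, so
$\phi\ne0$. By \eqref{eq:equiv}, $\phi$ lies in the space
$$
\cX=\{\xi\in\cE:\ t(3)\xi=\xi,\ d\xi=\epsilon\xi\}.
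$$

Next let $A_\alpha=3^{1-r}\alpha$ and $A_\beta=3^{1-r}\beta$. These numbers have sum
$3^{1-r}a_3$ and product $3$. For $\xi\in\cE$ and $B=a+3^n\Z_3$ we define
\begin{equation}
\mu_{\alpha,\xi}(B)=A_\alpha^{-n}\left(\xi(B)-A_\alpha^{-1}\xi(B^+)\right)\in W^*,
\label{eq:mudef}
\end{equation}
and similarly for $\beta$. By \eqref{eq:eigen} this is additive in $B$. So
$\mu_{\alpha,\xi}$ integrates the functions on $\Z_3^\times$ that are locally polynomial of
degree at most $k-2$. Over $\overline{E}$ these functions are spanned by the
$\chi(x)x^{r-1}$ with $\chi$ critical. For critical $\chi$ we write
$$
L_{\alpha,\xi}(\chi)=\int_{\Z_3^\times}\chi(x)\,x^{r-1}\,d\mu_{\alpha,\xi}.
$$
From the definitions we have
\begin{align}
L_{\alpha,t(u)\xi}(\chi)&=\chi(u)\,L_{\alpha,\xi}(\chi),\qquad u\in\Z_3^\times,
\label{eq:twist}\\
(A_\alpha-A_\beta)\,\xi(B)&=A_\alpha^{n+1}\mu_{\alpha,\xi}(B)-A_\beta^{n+1}\mu_{\beta,\xi}(B).
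\label{eq:invert}
\end{align}
In particular, for $\xi\in\cX$ we have $L_{\alpha,\xi}(\chi)=0$ unless $\chi$ has sign
$\epsilon$.

A locally analytic distribution $\mu$ on $\Z_3^\times$ has \textit{order $h$} if there is a
constant $C$ such that
\begin{equation}
\left|\int_{a+3^n\Z_3}\left(\frac{x-a}{3^n}\right)^jd\mu\right|_3\le C\,3^{nh}
\label{eq:order}
\end{equation}
for all $a\in\Z_3^\times$, $n\ge1$ and $j\ge0$. We need the following standard result; see
also \cite[\S II.3]{Co1}.

\begin{theorem}[Amice and V\'elu \cite{AV}, Vishik \cite{Vi}]
\label{thm:AVV}
Let $0\le h<k-1$.
\begin{enumerate}
\item[(i)] A linear form on the locally polynomial functions of degree at most $k-2$ that
satisfies \eqref{eq:order} for $j\le k-2$ extends uniquely to a distribution of order $h$.
\item[(ii)] The transform $\mu\mapsto\int\chi(x)x^{r-1}d\mu$ is a bijection from the
distributions of order $h$ to the pairs of power series $\sum b_mX^m$, one for each sign,
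with $\abs{b_m}_3=O(m^h)$.
\end{enumerate}
\end{theorem}

Let $h_\alpha=\ord_3\alpha$ and $h_\beta=\ord_3\beta$. Both are less than $k-1$, since
$\abs{a_3}_3<1$. By \eqref{eq:bounded} and \eqref{eq:mudef}, the form $\mu_{\alpha,\phi}$
satisfies \eqref{eq:order} with $h=h_\alpha$. Its extension is the part of sign $\epsilon$ of
the usual distribution $\mu_\alpha$ \cite[Chapter I, \S\S10--11]{MTT}. Its transform is the
function $L_\alpha$ of \eqref{eq:Ldef} on the characters of sign $\epsilon$. The same holds
for $\beta$.

\subsection{Removing a common zero}
\label{subsec:divide}

\begin{lemma}
\label{lem:divide}
Let $\chi_0:\Z_3^\times\to E^\times$ have sign $\epsilon$, and let $c=\chi_0(4)$. Suppose that
$L_\alpha$ and $L_\beta$ both vanish at $\chi_0$, and that they both vanish to order at least
two if $\chi_0$ is critical. Then
\begin{equation}
\phi=(\gamma-c)\phi'
\label{eq:divide}
\end{equation}
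for some bounded $\phi'\in\cX$.
\end{lemma}

\begin{proof}
We first solve \eqref{eq:divide} without regard to boundedness. Let $\cX_n$ be the space of
restrictions of elements of $\cX$ to the vertices within distance $n$ of the axis. These
vertices form finitely many orbits under $t(3)$, so $\cX_n$ is finite dimensional. The group
$t(\Z_3^\times)$ acts semisimply on $\cX_n$, and its eigencharacters are critical of sign
$\epsilon$. Thus $\cX_n$ is the direct sum of the kernel and the image of $\gamma-c$. Passing
to the inverse limit we have
$$
\cX=\ker(\gamma-c)\oplus\cX',
$$
where $\gamma-c$ is bijective on $\cX'$. We write
$$
\phi=\phi_0+(\gamma-c)\phi',\qquad \gamma\phi_0=c\phi_0,\qquad\phi'\in\cX'.
$$

If $\chi_0$ is not critical then $\ker(\gamma-c)=0$, and $\phi_0=0$. Suppose that $\chi_0$ is
critical. By \eqref{eq:twist} we have $L_{\alpha,\phi_0}(\chi)=0$ for every critical
$\chi\ne\chi_0$, and
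$$
L_{\alpha,\phi_0}(\chi_0)=L_\alpha(\chi_0)=0.
$$
Hence $\mu_{\alpha,\phi_0}$ vanishes on $\Z_3^\times$, and so does $\mu_{\beta,\phi_0}$. Since
$\alpha\ne\beta$, equation \eqref{eq:invert} shows that $\phi_0(B)=0$ for
$B\subset\Z_3^\times$. Then \eqref{eq:eigen} at $B=1+3\Z_3$ gives $\phi_0(\Z_3)=0$. By
invariance under $t(3)$ we again have $\phi_0=0$. So \eqref{eq:divide} holds.

It remains to bound $\phi'$. Write $L_\alpha=\sum b_mX^m$ and $X_0=c-1$, so that
$\abs{X_0}_3<1$. Since $L_\alpha$ vanishes at $X_0$, we have
$$
\frac{L_\alpha}{X-X_0}=\sum_{m=0}^\infty\left(\sum_{i>m}b_iX_0^{i-m-1}\right)X^m,
$$
and these coefficients are again $O(m^{h_\alpha})$. By Theorem \ref{thm:AVV}(ii) there is a
distribution $\nu_\alpha$ of order $h_\alpha$ whose transform is this series for the sign
$\epsilon$, and zero for the other sign.

By \eqref{eq:twist} and \eqref{eq:divide}, the transform of $\nu_\alpha$ equals
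$L_{\alpha,\phi'}(\chi)$ at every critical $\chi\ne\chi_0$. If $\chi_0$ is critical, then both
vanish at $\chi_0$: the first because $L_\alpha$ has a multiple zero, and the second because
$\phi'\in(\gamma-c)\cX'$. Therefore $\mu_{\alpha,\phi'}$ is the restriction of $\nu_\alpha$,
and it satisfies \eqref{eq:order} with $h=h_\alpha$. The same argument applies to $\beta$.

Now $3^{n(r-1)}A_\alpha^{n}=\alpha^n$ has absolute value $3^{-nh_\alpha}$. So by
\eqref{eq:invert} the numbers \eqref{eq:bounded}, with $\xi=\phi'$, are bounded over all balls
in $\Z_3^\times$. Every vertex is a translate, by a power of $t(3)$, of one of these balls or
of $\Z_3$. Since $t(3)\phi'=\phi'$, it follows that $\phi'$ is bounded.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}
\label{subsec:complete}

Let $\pi$ be the quotient of the space of finitely supported $E$-valued functions on $G/K$
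by the image of the adjacency operator minus $3^{1-r}a_3$. By Deligne's bound
$3^{1-r}a_3\ne\pm4$, so $\pi$ is an irreducible unramified principal series. The space $\cE$
is the algebraic dual of $\pi\otimes W$. Let $\widehat{\Pi}$ be the completion of
$\pi\otimes W$ with respect to the $\OO[G]$-module generated by $1_K\otimes W^\circ$. The
continuous linear forms on $\widehat{\Pi}$ are exactly the bounded elements of $\cE$.

Up to twist by a unitary character, $\widehat{\Pi}$ is the Banach space attached by Berger and
Breuil to the crystalline representation of weight $k$ with Frobenius eigenvalues $\alpha$ and
$\beta$. Their hypotheses are that $\alpha\ne\beta$ and $0<h_\alpha,h_\beta<k-1$, and these
hold here. We state the two results that we need.

\begin{theorem}[{Berger and Breuil \cite[\S\S4.3, 5.3]{BB}}]
\label{thm:BB}
The unitary Banach space representation $\widehat{\Pi}$ is non-zero, topologically
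irreducible and admissible.
\end{theorem}

\begin{theorem}[Berger \cite{Be}]
\label{thm:Berger}
For $E$ large enough, the reduction mod $\varpi$ of an open bounded $G$-stable lattice in
$\widehat{\Pi}$ is either irreducible and supersingular, or has the same composition factors,
with multiplicity, as
\begin{equation}
\Ind(\chi_1\otimes\chi_2\omega^{-1})\oplus\Ind(\chi_2\otimes\chi_1\omega^{-1})
\label{eq:packet}
\end{equation}
for some smooth characters $\chi_1,\chi_2:\Q_3^\times\to\F^\times$. Here $\Ind$ is
unnormalized induction from the upper triangular matrices.
\end{theorem}

We put $\Pi=\widehat{\Pi}\otimes\eta$. Both theorems hold for $\Pi$ as well. As linear forms
on $\Pi$ the $\phi_D$ satisfy $\sigma\phi_D=\phi_{\sigma D}$, and the bounded elements of
$\cX$ are invariant under $d$ and $t(3)$.

\begin{lemma}
\label{lem:lattice}
There is an open bounded $G$-stable lattice $\Pi^\circ\subset\Pi$, with
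$\phi(\Pi^\circ)\subset\OO$, whose reduction $V=\Pi^\circ/\varpi\Pi^\circ$ has the following
properties.
\begin{enumerate}
\item[(i)] The reduction of $\phi$ is non-zero on some $\gamma$-fixed vector of $V$.
\item[(ii)] There is no non-zero $T$-invariant linear form on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in\Pi$ let $\Phi_u(g)=\phi(gu)$. This is a continuous function $G\to E$ that satisfies
\eqref{eq:rel}. By \eqref{eq:manin} we have
\begin{equation}
\sup_{g\in G}\abs{\Phi_u(g)}_3=\sup_{g\in K}\abs{\Phi_u(g)}_3.
\label{eq:sup}
\end{equation}
Consider the $K$-equivariant map $u\mapsto\Phi_u|_K$ from $\Pi$ to the Banach space of
continuous functions $K\to E$. By \eqref{eq:sup} its kernel is $G$-stable. Since $\phi\ne0$,
Theorem \ref{thm:BB} shows that the map is injective. A continuous equivariant map between
admissible Banach space representations has closed image, by the theory of Schneider and
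Teitelbaum \cite[\S3]{ST}. So by the open mapping theorem \eqref{eq:sup} is a $G$-invariant
norm that defines the topology of $\Pi$. We let $\Pi^\circ$ be its unit ball.

The map $u\mapsto\Phi_u\bmod\varpi$ embeds $V$ in $\cS$, and the reduction of $\phi$ becomes
evaluation at the identity. By Lemma \ref{lem:socle} we have $\St\subset V$. The vector
$1_{\Z_3}$ is fixed by $\gamma$, and by \eqref{eq:Stemb} its value at the identity is $-1$. This
gives (i).

Since $\St$ occurs in $V$, we are in the second case of Theorem \ref{thm:Berger}, and one of
the two summands in \eqref{eq:packet} is $\Ind(1\otimes1)$. The other is then
$\Ind(\omega\otimes\omega^{-1})$. Because $\omega^2=1$, this is the twist of $\Ind(1\otimes1)$
by $\omega$. Hence $V$ has the four composition factors \eqref{eq:JH}, and (ii) follows from
Theorem \ref{thm:noform}.
\end{proof}

Now suppose that Theorem \ref{thm:main} fails at a character $\chi_0$ of sign $\epsilon$. The
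zeros in the open unit disc of a non-zero convergent power series over $E$ are algebraic over
$E$. If both series are identically zero, we may choose $\chi_0$ freely. So after enlarging $E$
we may assume that $\chi_0$ takes values in $E$. By Lemma \ref{lem:divide} there is a
continuous linear form $\phi'$ on $\Pi$, invariant under $d$ and $t(3)$, such that
\begin{equation}
\phi(u)=\phi'(\gamma^{-1}u)-c\,\phi'(u),\qquad c\equiv1\pmod\varpi.
\label{eq:last}
\end{equation}
Since $\phi'\ne0$, there is an integer $e$ with $\varpi^e\phi'(\Pi^\circ)=\OO$.

If $e\le0$, then $\phi'$ is integral on $\Pi^\circ$. By \eqref{eq:last} the reduction of $\phi$
vanishes on every $\gamma$-fixed vector of $V$. This contradicts Lemma \ref{lem:lattice}(i).

If $e>0$, we multiply \eqref{eq:last} by $\varpi^e$ and reduce. We see that the reduction of
$\varpi^e\phi'$ is a non-zero linear form on $V$ that is invariant under $\gamma$, $d$ and
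$t(3)$. Since $V$ is smooth, it is invariant under $T$. This contradicts Lemma
\ref{lem:lattice}(ii), and Theorem \ref{thm:main} is proved.

\section{Proof of the simple zero conjecture for $p=3$}
\label{sec:SZ}

We take $\epsilon=1$. Both $\phi$ and $x^{r-1}$ are fixed by $t(3)$, so the number
$\phi(3^n\Z_3)(x^{r-1})$ does not depend on $n$. It equals
$$
\ell=\frac1{\Omega^+}\int_0^{i\infty}f(z)z^{r-1}\,dz
=\frac{i^r(r-1)!}{(2\pi)^r\,\Omega^+}\,L(f,r).
$$
We apply \eqref{eq:mudef} to $\Z_3$ and to $3\Z_3$, and subtract. This gives the familiar
formulas
$$
L_\alpha(1)=\left(1-\frac{3^{r-1}}{\alpha}\right)^2\ell,\qquad
L_\beta(1)=\left(1-\frac{3^{r-1}}{\beta}\right)^2\ell.
$$
The substitution $z\mapsto-1/z$ shows that $\ell=(-1)^r\ell$. If $k\equiv2\pmod4$, then $r$ is
odd, and both functions vanish at $\chi=1$. The trivial character is critical, so by Theorem
\ref{thm:main}(ii) at least one of these two zeros is simple. This is \eqref{eq:SZ}, and Theorem
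\ref{thm:SZ} is proved.

\section{Conclusion}
\label{sec:end}

We have shown that the two $3$-adic $L$-functions of an eigenform of level one can vanish
together only at a critical character, and that one of them then has a simple zero. The prime
$3$ is special because $\Z_3^\times$ has no torsion other than $\pm1$. As a result each of the
two modular symbols of $f$ corresponds to a single disc of characters. Three problems remain.

\begin{enumerate}
\item[1.]
Show that each of $L_\alpha$ and $L_\beta$ has a simple zero at the center when
$k\equiv2\pmod4$. Lemma \ref{lem:divide} needs both functions at once, and our argument does
not say which of the two zeros is simple.
\item[2.]
Prove Theorem \ref{thm:main} for $p=5$ and $p=7$. For these primes each modular symbol has
$(p-1)/2$ components, and Lemma \ref{lem:lattice}(i) is needed for each component separately.
\item[3.]
Replace the calculation in Lemma \ref{lem:socle} by one with modular symbols of level $3M$,
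and so bound the number of common zeros for newforms of level $M$ independently of the weight.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AV}
Y.~Amice and J.~V\'elu, \emph{Distributions $p$-adiques associ\'ees aux s\'eries de Hecke},
Ast\'erisque \textbf{24--25} (1975), 119--131.

\bibitem{Be}
L.~Berger, \emph{Repr\'esentations modulaires de $\mathrm{GL}_2(\Q_p)$ et repr\'esentations
galoisiennes de dimension $2$}, Ast\'erisque \textbf{330} (2010), 263--279.

\bibitem{BB}
L.~Berger and C.~Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de
$\mathrm{GL}_2(\Q_p)$}, Ast\'erisque \textbf{330} (2010), 155--211.

\bibitem{Bert}
D.~Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de
Th\'eorie des Nombres, Paris 1980--81, Progr. Math. \textbf{22}, Birkh\"auser, 1982, 1--11.

\bibitem{Br}
C.~Breuil, \emph{S\'erie sp\'eciale $p$-adique et cohomologie \'etale compl\'et\'ee},
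Ast\'erisque \textbf{331} (2010), 65--115.

\bibitem{BPS}
K.~B\"uy\"ukboduk, R.~Pollack and S.~Sasaki, \emph{$p$-adic Gross--Zagier formula at critical
slope and a conjecture of Perrin-Riou}, arXiv:1811.08216.

\bibitem{Co1}
P.~Colmez, \emph{Fonctions d'une variable $p$-adique}, Ast\'erisque \textbf{330} (2010), 13--59.

\bibitem{Co2}
P.~Colmez, \emph{Repr\'esentations de $\mathrm{GL}_2(\Q_p)$ et $(\varphi,\Gamma)$-modules},
Ast\'erisque \textbf{330} (2010), 281--509.

\bibitem{CF}
J.~B.~Conrey and D.~W.~Farmer, \emph{Hecke operators and the nonvanishing of $L$-functions},
Topics in Number Theory, Math. Appl. \textbf{467}, Kluwer, 1999, 143--150.

\bibitem{Em05}
M.~Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of
$p$-adic reductive groups}, Duke Math. J. \textbf{130} (2005), 353--392.

\bibitem{Em10}
M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups
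II. Derived functors}, Ast\'erisque \textbf{331} (2010), 403--459.

\bibitem{Go}
F.~Q.~Gouv\^ea, \emph{Where the slopes are}, J. Ramanujan Math. Soc. \textbf{16} (2001), 75--99.

\bibitem{Ha}
K.~Hatada, \emph{Eigenvalues of Hecke operators on $\mathrm{SL}(2,\Z)$}, Math. Ann.
\textbf{239} (1979), 75--96.

\bibitem{Ko}
S.~Kobayashi, \emph{The $p$-adic Gross--Zagier formula for elliptic curves at supersingular
primes}, Invent. Math. \textbf{191} (2013), 527--629.

\bibitem{Ku}
M.~Kurihara, \emph{On the Tate Shafarevich groups over cyclotomic fields of an elliptic curve
with supersingular reduction I}, Invent. Math. \textbf{149} (2002), 195--224.

\bibitem{KP}
M.~Kurihara and R.~Pollack, \emph{Two $p$-adic $L$-functions and rational points on elliptic
curves with supersingular reduction}, $L$-functions and Galois Representations, London Math.
Soc. Lecture Note Ser. \textbf{320}, Cambridge Univ. Press, 2007, 300--332.

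\bibitem{Ma}
Yu.~I.~Manin, \emph{Periods of parabolic forms and $p$-adic Hecke series}, Mat. Sb.
\textbf{92(134)} (1973), 378--401.

\bibitem{MTT}
B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch
and Swinnerton-Dyer}, Invent. Math. \textbf{84} (1986), 1--48.

\bibitem{PR87}
B.~Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques},
Invent. Math. \textbf{89} (1987), 455--510.

\bibitem{PR95}
B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques},
Ast\'erisque \textbf{229} (1995).

\bibitem{PW}
R.~Pollack and T.~Weston, \emph{Mazur--Tate elements of nonordinary modular forms},
Duke Math. J. \textbf{156} (2011), 349--385.

\bibitem{ST}
P.~Schneider and J.~Teitelbaum, \emph{Banach space representations and Iwasawa theory},
Israel J. Math. \textbf{127} (2002), 359--380.

\bibitem{Vi}
M.~M.~Vishik, \emph{Non-Archimedean measures connected with Dirichlet series}, Mat. Sb.
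\textbf{99(141)} (1976), 248--260.

\end{thebibliography}

\end{document}
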